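# Mapping class groups are W\*-superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a connected orientable surface of finite type with $\chi(S)\le-3$, for instance a closed surface of genus at least 3. We prove that $\mathrm{Mod}(S)$ is determined among all countable groups by its von Neumann algebra, and by its reduced C\*-algebra. The same holds for every subgroup containing a nontrivial power of each Dehn twist. We also prove that these groups are superrigid for von Neumann equivalence, which extends Kida's measure equivalence rigidity theorem to noncommutative couplings.

## 1. Introduction

A countable group $\Gamma$ is *W\*-superrigid* if $L(\Gamma)\cong L(H)$ implies $\Gamma\cong H$ for every countable group $H$. It is *C\*-superrigid* if the same holds for $C_r^*$.

### Previous results

The first W\*-superrigid groups were the generalized wreath products of Ioana, Popa and Vaes [IPV]. Later examples include left-right wreath products [BV], amalgamated free products [CI], wreath-like products with property (T) [CIOS], and the direct products of [CD] and [ACF]. These groups were constructed so that deformation/rigidity methods apply to them.

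For mapping class groups, the strongest results in this direction concern actions on measure spaces. Kida [K2] proved that a group measure equivalent to $\mathrm{Mod}(S)$ is virtually isomorphic to it; measurable self-embeddings are treated in [SE]. Chifan, Ioana and Kida [CIK] proved W\*-superrigidity for the free ergodic *actions* of central quotients of braid groups. For the group factors themselves, Chifan, Kida and Pant [CKP] proved primeness in low genus.

An isomorphism of group factors does not provide a measure coupling, so Kida's theorem does not apply to it. To my knowledge, it was open even whether $L(\mathrm{Mod}(S_g))$ depends on the genus $g\ge3$.

### New results

Throughout, $S$ and $S'$ are connected orientable surfaces, closed or with finitely many punctures, of Euler characteristic at most $-3$. Let $G=\mathrm{Mod}^\pm(S)$ be the extended mapping class group. Call a subgroup of $G$ *twist-rich* if it contains a nontrivial power of every Dehn twist.

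Every finite-index subgroup is twist-rich. Examples include $\mathrm{Mod}(S)$ and the central quotients of the braid and pure braid groups on at least four strands. The subgroup generated by the $k$-th powers of all Dehn twists is also twist-rich, for any $k\ge 1$.

**Theorem A.** *Let $\Gamma\le G$ be twist-rich, let $H$ be any countable group, and let $\theta:L(H)\to L(\Gamma)^t$ be a $*$-isomorphism, where $t>0$. Then $t=1$. Moreover, there are an isomorphism $\delta:H\to\Gamma$, a character $\chi:H\to\mathbb T$ and a unitary $U\in L(\Gamma)$ with*
$$\theta(\lambda_h)=\chi(h)\,U\lambda_{\delta(h)}U^*\qquad(h\in H).$$

Von Neumann equivalence [IPR], recalled in §3, is implied both by measure equivalence and by isomorphism of group von Neumann algebras.

**Theorem B.** *If a countable group $H$ is von Neumann equivalent to a twist-rich $\Gamma\le G$, then there is a homomorphism $H\to G$ with finite kernel whose image is commensurable with $\Gamma$.*

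**Corollary C.** *Let $\Gamma\le G$ be twist-rich.*

1. *$\Gamma$ is C\*-superrigid.*
2. *$L(\Gamma)$ has trivial fundamental group, and $\mathrm{Out}(L(\Gamma))\cong\mathrm{Hom}(\Gamma,\mathbb T)\rtimes\mathrm{Out}(\Gamma)$.*
3. *$L(\mathrm{Mod}(S))$ and $L(\mathrm{Mod}(S'))$ are stably isomorphic only if $S$ and $S'$ are homeomorphic.*

### Method and credits

The starting point is the scheme of Curda and Drimbe [CD], which builds on [IPV, CI]. One applies the comultiplication of the unknown group, and a solidity theorem forces subalgebras with non-amenable commutant into peripheral subgroups. One then recovers the peripheral structure, and uniqueness of the trace gives C\*-superrigidity. Here the peripheral subgroups are the curve stabilizers.

Since we have no amalgam decomposition to use, two new ingredients are needed.

- A solidity theorem relative to curve stabilizers (§4). It combines the boundary method of Adams and Kida [K1] with Ozawa's tensor norm argument [Oz].
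- A noncommutative version of Ivanov's theorem (§6). Matching curve stabilizers produces only a quantum permutation of the curves, in Wang's sense, and we prove that its entries commute. The proof uses Luo's lemmas [Lu] and the device of inserting partitions of unity, as in [Sc].

The formalism of §3 is a variant of Popa's intertwining [Po] and of Kida's canonical reduction systems. Section 7 adapts Furman's argument [Fu], in the form given in [BFS].

## 2. Facts about surfaces

A *curve* is an isotopy class of essential, non-peripheral simple closed curves. In the curve graph $\mathcal C(S)$ we write $a\sim b$ if $a\ne b$ and $i(a,b)=0$. A *multicurve* is a clique. Maximal multicurves have $\xi(S)=3g-3+n\ge2$ elements, where $g$ is the genus and $n$ the number of punctures. We write $D_a$ for the Dehn twist about $a$.

**(S1) Twists** [FM]. We have $gD_ag^{-1}=D_{ga}^{\pm1}$, and any nontrivial power of $D_a$ determines $a$. If $i(a,b)>0$, the curves $D_a^kb$ are distinct, and sufficiently high powers of $D_a,D_b$ generate a free group of rank two.

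**(S2) Filling.** A nonempty set $R$ of curves fills a possibly disconnected subsurface, which is already filled by a finite subset $F\subset R$. If this subsurface is $S$, then the pointwise stabilizer of $F$ is finite, and every nonzero measured lamination intersects a member of $F$. Otherwise, some boundary component $a$ is a curve. It satisfies $i(a,b)=0$ for all $b\in R$, and it has finite orbit under the stabilizer of $F$. Also $i(a,\zeta)=0$ for every measured lamination $\zeta$ with $i(F,\zeta)=0$.

We put
$$\partial R=\{a\in R: i(a,b)=0\text{ for all }b\in R\}.$$
This set has at most $\xi(S)$ elements.

**(S3) The Ivanov–Korkmaz–Luo theorem** [Lu, main theorem and Lemma 2.1]. The map $G\to\mathrm{Aut}\,\mathcal C(S)$ is an isomorphism. If $\mathcal C(S)\cong\mathcal C(S')$, then $S\cong S'$.

**(S4) The boundary** [Kl, KM], [K1, Theorem 1.4]. Let $\mathcal{PML}$ be the compact metrizable space of projective measured laminations. Let $\mathcal{MIN}$ be the Borel subset of laminations that intersect every curve. There is a continuous equivariant map from $\mathcal{MIN}$ to the Gromov boundary $\partial\mathcal C(S)$, which is a standard Borel space. If $\zeta\in\mathcal{MIN}$ and $i(\zeta,\zeta')=0$, then $\zeta'\in\mathcal{MIN}$ and $\zeta,\zeta'$ have the same image.

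Kida proved that $\mathrm{Mod}(S)$ acts amenably on $\partial\mathcal C(S)$ for every quasi-invariant probability measure. Amenability of an action passes to finite-index overgroups and to subgroups. We use its Reiter form [AR, Chapter 3]: for $\Gamma\le G$ and a $G$-quasi-invariant probability measure $\nu$, there are Borel maps $m_n:\partial\mathcal C(S)\to\mathrm{Prob}(\Gamma)$ with
$$\int\|m_n(gx)-g\,m_n(x)\|_1\,d\nu(x)\to0\qquad(g\in\Gamma).$$

Further results from [Lu] are stated in §6.

**Lemma 2.1.** *Let $\Gamma\le G$ be twist-rich.*

1. *The only curves with finite orbit under the pointwise stabilizer in $\Gamma$ of a multicurve $m$ are the members of $m$.*
2. *Every $x\ne1$ in $G$ has infinitely many conjugates under each finite-index subgroup of $\Gamma$. In particular, $\Gamma$ is icc.*
3. *For each curve $a$, the group $\Gamma\cap\langle D_a\rangle$ is infinite cyclic and normal in the stabilizer $\Gamma_a$. Its centralizer in $\Gamma$ is non-amenable.*

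*Proof.* (1) A curve outside $m$ intersects some curve $b$ with $i(b,m)=0$. Apply powers of $D_b$.

(2) An element with finitely many such conjugates commutes with a nontrivial power of every twist. It therefore fixes all curves, and is trivial by (S3).

(3) Since $\xi(S)\ge2$, there are two intersecting curves disjoint from $a$. Apply (S1). ∎

## 3. Couplings

A *coupling* of countable groups $\Lambda,\Gamma$ consists of a nonzero von Neumann algebra $B$ with separable predual, a faithful normal semifinite trace $\mathrm{Tr}$, and commuting representations $u:\Lambda\to\mathcal U(B)$ and $v:\Gamma\to\mathcal U(B)$. We require projections $e,f$ of finite trace, called *fundamental domains*, with
$$\sum_{g\in\Gamma}v_gev_g^*=1=\sum_{k\in\Lambda}u_kfu_k^*.$$

Two groups are *von Neumann equivalent* if they admit a coupling. The definition in [IPR] allows arbitrary commuting trace-preserving actions. It reduces to ours by passing to the crossed product, and then to the subalgebra generated by the group unitaries, $e$ and $f$.

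The matrix units $v_gev_h^*$ give an identification
$$B=N\bar\otimes\mathbb B(\ell^2\Gamma),\qquad N=eBe,\qquad v_g=1\otimes\lambda_g.\tag{3.1}$$
Thus $M:=B\cap v(\Gamma)'=N\bar\otimes\rho(\Gamma)''$, where $\rho$ is the right regular representation. The algebra $M$ contains $u(\Lambda)$ and has the faithful normal finite trace $\tau(x)=\mathrm{Tr}(exe)$.

Sections 3–6 prove the following theorem.

**Theorem 3.1.** *Let $(B,u,v)$ be a coupling of twist-rich groups $\Lambda\le\mathrm{Mod}^\pm(S)$ and $\Gamma\le\mathrm{Mod}^\pm(S')$. There are projections $P_x\in B$, indexed by the graph isomorphisms $x:\mathcal C(S)\to\mathcal C(S')$, such that*
$$\sum_xP_x=1,\qquad (u_kv_g)P_x(u_kv_g)^*=P_{gxk^{-1}}.$$

Fix such a coupling. Write $\mathcal C,\mathcal C'$ for the two curve graphs. We use Greek letters for vertices of $\mathcal C$ and Roman letters for vertices of $\mathcal C'$.

Let $K\le\Lambda$. A *$K$-measure* on a countable $\Gamma$-set $X$ is a family $(T_x)_{x\in X}$ of positive elements of $B\cap u(K)'$ with
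$$v_gT_xv_g^*=T_{gx},\qquad\sum_xT_x\le1.$$
For $a\in\mathcal C'$, let $r_K(a)$ be the supremum of the support projections of $T_a$, taken over all $K$-measures $T$ on $\mathcal C'$. Then
$$v_gr_K(a)v_g^*=r_K(ga),\qquad u_kr_K(a)u_k^*=r_{kKk^{-1}}(a).\tag{3.2}$$

Exchanging the two groups defines, for $L\le\Gamma$, the $L$-measures on $\Lambda$-sets and the projections $r_L(\alpha)$. Every result below has a symmetric version.

**Lemma 3.2.** *Let $T$ be a $K$-measure on $X$, let $x\in X$, and let $T'$ be a $\Gamma_x$-measure on a $\Lambda$-set $Y$. If $T_xT'_y\ne0$, then the orbit $Ky$ is finite.*

*Proof.* For $y\in Y$, put
$$Z_y=\sum_{g\in\Gamma/\Gamma_x}v_gT_x^{1/2}T'_yT_x^{1/2}v_g^*\in M_+.$$
Then $\sum_yZ_y\le1$, and $u_kZ_yu_k^*=Z_{ky}$ for $k\in K$. Hence $y\mapsto\tau(Z_y)$ is summable and $K$-invariant. It is positive whenever $T_xT'_y\ne0$. ∎

**Lemma 3.3.**

1. *Each $r_K(a)$ commutes with every member of every $K$-measure. In particular, the $r_K(a)$ commute with one another.*
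2. *Let $L=\Gamma_{a_1}\cap\dots\cap\Gamma_{a_n}$ and $r=r_K(a_1)\cdots r_K(a_n)$. If $Lc$ is finite, then $r\le r_K(c)$. If $L$ is finite and $K$ is infinite, then $r=0$.*

*Proof.* (1) Let $T$ and $A$ be $K$-measures on $X$ and $\mathcal C'$ respectively. Then $a\mapsto\sum_xT_xA_aT_x$ is a $K$-measure on $\mathcal C'$. So the range of $T_xA_a^{1/2}$ lies in that of $r_K(a)$. Varying $A$ shows that the self-adjoint operator $T_x$ preserves the range of $r_K(a)$.

(2) Given $K$-measures $A^1,\dots,A^n$ on $\mathcal C'$, define a $K$-measure on $(\mathcal C')^n$ by
$$T_{(b_1,\dots,b_n)}=(A^1_{b_1}\cdots A^n_{b_n})(A^1_{b_1}\cdots A^n_{b_n})^*.$$
Let $x=(a_1,\dots,a_n)$. Suppose a vector $\eta$ is killed by all the resulting $T_x$, so that $A^n_{a_n}\cdots A^1_{a_1}\eta=0$ for all choices. Varying $A^n$ replaces the leftmost factor by $r_K(a_n)$, which we move to the right using (1). Repeating this gives $r\eta=0$. Thus $r$ lies below the supremum of the supports of these $T_x$.

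If $O=Lc$ is finite, then
$$a\longmapsto|O|^{-1}\sum_{gL:\ a\in gO}T_{gx}$$
is a $K$-measure whose value at $c$ dominates $|O|^{-1}T_x$. Hence $r\le r_K(c)$.

If $L$ is finite, then $T'_k=|L|^{-1}\sum_{g\in L}v_gu_kfu_k^*v_g^*$ is an $L$-measure on $\Lambda$ with sum 1. For infinite $K$, Lemma 3.2 gives $T_xT'_k=0$ for all $k$. So $T_x=0$, and $r=0$. ∎

**Lemma 3.4.** *Let $K\lhd K'\le\Lambda$ with $K$ infinite. If $\bigvee_ar_K(a)=1$, then $\bigvee_ar_{K'}(a)=1$.*

*Proof.* The commuting projections $r_K(a)$ have a joint spectral measure $\Pi$ on the space of subsets $R\subset\mathcal C'$, with $\Pi\{R:a\in R\}=r_K(a)$. By (3.2), it is $\Gamma$-equivariant and commutes with $u(K')$.

By the hypothesis and Lemma 3.3(2), almost every $R$ has the following properties:

- $R$ is nonempty;
- no finite subset of $R$ has finite pointwise stabilizer in $\Gamma$;
- $R$ contains every curve with finite orbit under such a stabilizer.

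By (S2), $\partial R\neq\emptyset$ almost everywhere. Therefore
$$T_a=\int\frac{1_{\partial R}(a)}{|\partial R|}\,d\Pi(R)$$
is a $K'$-measure with $\sum_aT_a=1$. ∎

## 4. Solidity relative to curve stabilizers

**Proposition 4.1.** *If $K=\langle k\rangle\le\Lambda$ has non-amenable centralizer $C$ in $\Lambda$, then $\bigvee_ar_K(a)=1$.*

*Proof.* Put $z=1-\bigvee_ar_K(a)$. By (3.2), $z$ commutes with $v(\Gamma)$ and $u(C)$. We assume $z\ne0$ and prove that $C$ is amenable.

Using (3.1), represent $B$ on $\mathcal H=L^2(N)\otimes\ell^2\Gamma=L^2(M,\tau)$, and regard $\ell^\infty(\Gamma)$ as a subalgebra of $B$.

**Step 1: averaging along $K$.** Fix a Banach limit $\mathrm{Lim}$. Let $\mathcal L$ be the separated completion of the space of bounded sequences in $\mathcal H$ for the form $\mathrm{Lim}_j\langle\eta_j,\eta'_j\rangle$. The termwise action of $B$ is a unital $*$-representation $\pi$ on $\mathcal L$, which need not be normal. Define an isometry $V:\mathcal H\to\mathcal L$ by $V\eta=(u_k^j\eta)_j$.

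If $T\in B$ commutes with $u_k$, then $\pi(T)V=VT$. For any $T\in B$, the operator $V^*\pi(T)V$ commutes with $B'$ and, by shift invariance, with $u_k$. So it lies in $B\cap u(K)'$.

Let $P$ be the regular spectral measure on the Stone–Čech compactification $\beta\Gamma$ associated with $\pi|_{\ell^\infty(\Gamma)}$. For Borel sets $E\subset\beta\Gamma$, put $\Phi(E)=V^*P(E)V$. Since $P(E)\in\pi(B)''$, we have $\Phi(E)\in B\cap u(K)'$.

By uniqueness of the spectral measure, conjugation by $\pi(v_g)$ sends $P(E)$ to $P(gE)$, and conjugation by $\pi(1\otimes\rho_s)$ sends it to $P(Es^{-1})$. In particular,
$$v_g\Phi(E)v_g^*=\Phi(gE).$$

**Step 2: if $E$ is right $\Gamma$-invariant, then $\Phi(E)$ commutes with $u(C)$.** For such $E$, the projection $P(E)$ commutes with $\pi(M_0)$, where $M_0=N\otimes_{\rm alg}\rho(\mathbb C\Gamma)$. Thus for $x\in M_0$ and $\eta,\eta'\in M\subset\mathcal H$,
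$$\langle P(E)\pi(x)V\eta,V\eta'\rangle=\langle P(E)V\eta,\pi(x^*)V\eta'\rangle.$$
Since $u_k\in M$, we have $\|\pi(x)V\eta\|\le\|x\|_2\|\eta\|_\infty$ for every $x\in M$. Both sides are therefore $\|\cdot\|_2$-continuous in $x$, and the identity extends to all $x\in M$. Taking $x=u_c$ with $c\in C$ proves the claim.

**Step 3: passing to the boundary.** Fix $a_0\in\mathcal C'$. Let $J:\beta\Gamma\to\mathcal{PML}(S')$ be the continuous extension of $g\mapsto ga_0$. Put $\Omega=J^{-1}(\mathcal{MIN})$, and let $b:\Omega\to\partial\mathcal C'$ be the composition of $J$ with the map in (S4). Both $J$ and $b$ are left equivariant.

We claim that $\Omega$ and $b$ are right invariant. For $\omega\in\Omega$ and $s\in\Gamma$, the pair $(J(\omega),J(\omega s))$ is the limit of a sequence $(g_na_0,g_nsa_0)$. Normalize laminations by their length $\ell$ in a fixed hyperbolic metric. Since $J(\omega)$ is not a curve, $\ell(g_na_0)\to\infty$, while $\ell(g_nsa_0)$ is bounded away from zero. Hence
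$$i(J(\omega),J(\omega s))=\lim_n\frac{i(a_0,sa_0)}{\ell(g_na_0)\,\ell(g_nsa_0)}=0.$$
The claim follows from (S4).

For $\omega\notin\Omega$, the set $R_\omega=\{a:i(a,J(\omega))=0\}$ is nonempty. By (S2), so is $\partial R_\omega$. The operators
$$T_a=\int_{\beta\Gamma\setminus\Omega}\frac{1_{\partial R_\omega}(a)}{|\partial R_\omega|}\,d\Phi(\omega)$$
form a $K$-measure with sum $\Phi(\beta\Gamma\setminus\Omega)$. By the definition of $z$, we get $z\Phi(\beta\Gamma\setminus\Omega)=0$.

It follows that $\Psi(E)=z\Phi(b^{-1}E)z$ is a $\Gamma$-equivariant positive operator-valued measure on $\partial\mathcal C'$ with total mass $z$. Let $\mathcal D\subset\mathbb B(z\mathcal H)$ be the C\*-algebra generated by $zu(C)$ and $zB'$. It commutes with $zv(\Gamma)$ and, by Step 2, with $\Psi$.

**Step 4: a norm estimate.** Choose a $\mathrm{Mod}^\pm(S')$-quasi-invariant probability measure $\nu$ whose null sets are $\Psi$-null. For example, compose $\Psi$ with a faithful normal state and take a convex combination of all translates.

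Let $\mathcal K$ be the separated completion of $L^\infty(\nu)\otimes_{\rm alg}z\mathcal H$ for the form
$$\langle F\otimes\eta,F'\otimes\eta'\rangle=\langle\Psi(\overline{F'}F)\eta,\eta'\rangle.$$
It carries a normal representation of $L^\infty(\nu)$ and a covariant unitary representation $\tilde v_g(F\otimes\eta)=gF\otimes v_g\eta$. It also carries a representation $d\mapsto\tilde d=1\otimes d$ of $\mathcal D$, commuting with both. The inclusion $\eta\mapsto1\otimes\eta$ of $z\mathcal H$ respects the actions of $\Gamma$ and $\mathcal D$.

With $m_n$ as in (S4), define isometries $W_n:\mathcal K\to\mathcal K\otimes\ell^2\Gamma$ by
$$W_n\eta=\sum_{h\in\Gamma}m_n(\cdot)(h)^{1/2}\eta\otimes\delta_h.$$
They intertwine $\tilde d$ with $\tilde d\otimes1$. The inequality $(\sqrt s-\sqrt t)^2\le|s-t|$ and (S4) show that $W_n\tilde v_g-(\tilde v_g\otimes\lambda_g)W_n\to0$ strongly. For finite sums with $d_g\in\mathcal D$, we obtain
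$$\Big\|\sum d_gv_g\Big\|_{\mathbb B(z\mathcal H)}\le\Big\|\sum\tilde d_g\tilde v_g\otimes\lambda_g\Big\|=\Big\|\sum\tilde d_g\otimes\lambda_g\Big\|\le\Big\|\sum d_g\otimes\lambda_g\Big\|_{\min}.$$
The equality is Fell's absorption principle.

**Step 5: an invariant mean.** By Step 4, $d\otimes\lambda_g\mapsto dv_g$ defines a $*$-homomorphism $\mathcal D\otimes_{\min}C_r^*(\Gamma)\to\mathbb B(z\mathcal H)$. By Arveson's theorem, it has a unital completely positive extension $\widetilde{\mathcal E}$ to $\mathbb B(z\mathcal H)\otimes_{\min}C_r^*(\Gamma)$. Put $\mathcal E(T)=\widetilde{\mathcal E}(T\otimes1)$.

By the multiplicative domain theorem, $\mathcal E$ is $\mathcal D$-bimodular and its range commutes with $zv(\Gamma)$. Since $zB'\subset\mathcal D$, it maps $zBz=(zB')'$ into itself, and hence into $zMz$. Therefore
$$\psi(T)=\tau(\mathcal E(zTz))/\tau(z)$$
is a state on $B$ that is invariant under conjugation by $u(C)$.

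Now $A\mapsto\psi\big(\sum_{l\in A}u_lfu_l^*\big)$ is a left $C$-invariant mean on $\Lambda$. Since $C$ acts freely on $\Lambda$, it is amenable. ∎

## 5. Matching the curves

**Proposition 5.1.** *The projections $p_{\alpha a}=r_{\Lambda_\alpha}(a)$ satisfy $(u_kv_g)p_{\alpha a}(u_kv_g)^*=p_{k\alpha,ga}$, as well as:*

- **(Q1)** *$\sum_ap_{\alpha a}=1$ for each $\alpha$, and $\sum_\alpha p_{\alpha a}=1$ for each $a$.*
- **(Q2)** *If $p_{\alpha a}p_{\beta b}\ne0$, then $\alpha\sim\beta\iff a\sim b$.*
- **(Q3)** *If $\alpha\sim\beta$, then $p_{\alpha a}$ and $p_{\beta b}$ commute for all $a,b$.*

We call $(p_{\alpha a})_a$ *row $\alpha$*, and $(p_{\alpha a})_\alpha$ *column $a$*.

*Proof.* Equivariance is (3.2). Apply Proposition 4.1 and Lemma 3.4 to $\Lambda\cap\langle D_\alpha\rangle\lhd\Lambda_\alpha$, using Lemma 2.1(3). This gives $\bigvee_ap_{\alpha a}=1$. Symmetrically, the projections $p'_{\alpha a}=r_{\Gamma_a}(\alpha)$ satisfy $\bigvee_\alpha p'_{\alpha a}=1$.

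If $p_{\alpha a}p'_{\beta a}\ne0$, then $\Lambda_\alpha\beta$ is finite by Lemma 3.2, so $\beta=\alpha$ by Lemma 2.1(1). For fixed $a$, the projections $p'_{\beta a}$ commute and have supremum 1. Hence $p_{\alpha a}\le p'_{\alpha a}$, and equality holds by symmetry. Thus each column consists of orthogonal projections with supremum 1. The same is true of each row, which proves (Q1).

Let $\alpha\sim\beta$ and $K=\Lambda_\alpha\cap\Lambda_\beta$. Rows $\alpha$ and $\beta$ are $K$-measures, so $r_K(c)\ge p_{\alpha c}+p_{\beta c}$. Column $c$ is a $\Gamma_c$-measure, so Lemmas 3.2 and 2.1(1) give $r_K(c)p_{\gamma c}=0$ for $\gamma\notin\{\alpha,\beta\}$. Therefore
$$r_K(c)=p_{\alpha c}+p_{\beta c}\qquad(c\in\mathcal C').\tag{5.1}$$
By Lemma 3.3(1), this projection commutes with row $\beta$. Hence so does $p_{\alpha c}$, which proves (Q3).

Suppose also that $q=p_{\alpha a}p_{\beta b}\ne0$. Then $a\ne b$ by (Q1). If $i(a,b)>0$, the curve $c=D_ab\notin\{a,b\}$ has finite orbit under $\Gamma_a\cap\Gamma_b$. Lemma 3.3(2) gives $q\le r_K(a)r_K(b)\le r_K(c)$, whereas (5.1) gives $q\,r_K(c)=0$. This contradiction shows that $a\sim b$. The converse implication in (Q2) follows by symmetry. ∎

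## 6. A noncommutative Ivanov theorem

**Theorem 6.1.** *Any projections $(p_{\alpha a})_{\alpha\in\mathcal C,\,a\in\mathcal C'}$ satisfying (Q1)–(Q3) commute with one another.*

### Topological input

Two curves are *Farey neighbours* if they intersect once, or twice with opposite signs. They then fill a one-holed torus or a four-holed sphere $Y$. Slopes identify the curves in $Y$ with $\mathbb P^1(\mathbb Q)$, canonically up to $\mathrm{PGL}_2(\mathbb Z)$. Under this identification, Farey neighbours are the edges of the Farey graph.

Placing a vertex at $\infty$ shows three properties of the Farey graph:

- the neighbours of a vertex form a bi-infinite path;
- two distinct vertices have at most two common neighbours;
- the endpoints of an edge have exactly two common neighbours, which are harmonic conjugates with respect to those endpoints.

All three also hold for the image of the Farey graph under any element of $\mathrm{PGL}_2(\mathbb Q)$.

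We use three results from [Lu]. Here $S_{g,n}$ has genus $g$ and $n$ holes.

**(L1)** (§4, Case 1 and Lemma 4.2.) Two curves in $S_{0,5}$ are Farey neighbours if and only if they are non-adjacent vertices of an induced pentagon in $\mathcal C(S_{0,5})$.

**(L2)** (Lemma 2.1 and its proof.) The quotient of $S_{1,2}$ by its hyperelliptic involution, with the branch points removed, is $S_{0,5}$. Sending a curve to a component of its preimage is an isomorphism $\mathcal C(S_{0,5})\to\mathcal C(S_{1,2})$.

**(L3)** (Lemma 3.2.) Suppose $i(\alpha,\beta)\ge2$ and $\alpha,\beta$ are not Farey neighbours. Then there are Farey neighbours $\beta_1,\beta_2$ with the following properties. Their two common Farey neighbours in the subsurface they fill are $\beta$ and a curve $\beta'$. Each of $\beta_1,\beta_2,\beta'$ has smaller intersection number with $\alpha$ than $\beta$ does.

For a multicurve $m$, let $\mathrm{lk}(m)$ be the graph of curves adjacent to all its members. Now let $m=(m_1,\dots,m_{\xi-1})$ be an ordered multicurve with one fewer member than a pants decomposition, and put $m^-=(m_2,\dots,m_{\xi-1})$. Exactly one complementary component $Y$ of $m$ is not a pair of pants, and $\mathrm{lk}(m)$ is the set of curves in $Y$. For $a,b\in\mathrm{lk}(m)$, write
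$$a\approx b\iff a\text{ and }b\text{ are joined by a walk of length three in }\mathrm{lk}(m^-).$$

**Lemma 6.2.** *The relation $\approx$ is either empty or the image of the Farey relation under an element of $\mathrm{PGL}_2(\mathbb Q)$. For some ordering of $m$, it is the Farey relation itself.*

*Proof.* The graph $\mathrm{lk}(m^-)$ has no triangles. A walk witnessing $a\approx b$, together with $m_1$, is therefore an induced pentagon.

If $m_1$ does not border $Y$, then $\mathrm{lk}(m^-)$ is bipartite and $\approx$ is empty. Otherwise, regluing $m_1$ enlarges $Y$ to a surface $Z\cong S_{0,5}$ or $S_{1,2}$, and $\mathrm{lk}(m^-)=\mathcal C(Z)$. If $Z\cong S_{0,5}$, then $\approx$ is the Farey relation by (L1).

If $Z\cong S_{1,2}$, we may assume that its hyperelliptic involution $\iota$ preserves $m_1$ and $Y$. By (L1) and (L2), $\approx$ is the lift of the Farey relation of $Y/\iota$. Treat holes and branch points as marked points. There are two cases.

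- $Y$ is a torus $\mathbb R^2/\mathbb Z^2$, and $\iota=-1$. Lifting preserves slopes, so $\approx$ is the Farey relation.
- $Y$ is a sphere and lies on both sides of $m_1$. Then $\iota$ is a rotation exchanging its four marked points in pairs. Identify $Y$ with $(\mathbb R^2/\mathbb Z^2)/\pm1$ so that $\iota$ is translation by $(\frac12,0)$. Then $Y/\iota=(\mathbb R^2/(\frac12\mathbb Z\oplus\mathbb Z))/\pm1$. So $\approx$ is the Farey relation for the lattice $\frac12\mathbb Z\oplus\mathbb Z$, which is a $\mathrm{PGL}_2(\mathbb Q)$-image of the usual one.

Finally, the ambient surface has Euler characteristic at most $-3$, while $\chi(Y)\ge-2$. So some member of $m$ has $Y$ on one side and a pair of pants on the other. Taking it as $m_1$ gives the Farey relation. ∎

### Proof of Theorem 6.1

By (Q2) and (Q3), columns indexed by adjacent curves commute. The hypotheses are therefore symmetric in the two surfaces.

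For an ordered multicurve $\mu$ in $S$, the products $q_m=\prod_ip_{\mu_im_i}$ are projections with sum 1. They vanish unless $m$ is a multicurve. Applying this to pants decompositions, and using symmetry, gives $\xi(S)=\xi(S')=:\xi$.

**Step 1: localization.** Let $\mu$ have $\xi-1$ members, ordered so that $\approx$ is the Farey relation on $\mathrm{lk}(\mu)$. Fix $m$ with $q=q_m\ne0$. By (Q1)–(Q3), the elements
$$q_{\alpha a}=q\,p_{\alpha a}\qquad(\alpha\in\mathrm{lk}(\mu),\ a\in\mathrm{lk}(m))$$
are projections whose rows and columns sum to $q$. We claim that
$$q_{\alpha a}q_{\beta b}\ne0\quad\Longrightarrow\quad(\alpha\approx\beta\iff a\approx b).\tag{6.1}$$

Put $q^-=\prod_{i\ge2}p_{\mu_im_i}$, and suppose $\alpha\sim\gamma\sim\gamma'\sim\beta$ is a walk in $\mathrm{lk}(\mu^-)$. Inserting rows $\gamma$ and $\gamma'$, we find $c,c'$ with
$$q^-p_{\alpha a}p_{\gamma c}p_{\gamma'c'}p_{\beta b}\ne0.$$
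The projection $q^-$ commutes with the other four factors. So (Q2) shows that $a\sim c\sim c'\sim b$ is a walk in $\mathrm{lk}(m^-)$. Inserting columns proves the converse, and (6.1) follows.

In particular, $\approx$ is nonempty on $\mathrm{lk}(m)$. By Lemma 6.2, it is a projective image of the Farey relation.

For fixed $\alpha$ and $a$, consider the projections $E=\sum_{\gamma\approx\alpha}q_{\gamma a}$ and $F=\sum_{c\approx a}q_{\alpha c}$. By (6.1), $E(q-F)=0=(q-E)F$. Hence $E=EF=F$, that is,
$$\sum_{\gamma\approx\alpha}q_{\gamma a}=\sum_{c\approx a}q_{\alpha c}.\tag{6.2}$$

**Step 2: rows of Farey neighbours commute.** Given Farey neighbours $\alpha,\beta$, choose $\mu$ as in Step 1 with $\alpha,\beta\in\mathrm{lk}(\mu)$. Fix $m$ with $q_m\neq0$, and fix $b\in\mathrm{lk}(m)$. List the $\approx$-neighbours of $\beta$ and of $b$ along their paths as $(\alpha_j)_{j\in\mathbb Z}$ and $(a_l)_{l\in\mathbb Z}$.

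Apply (6.2) to $(\alpha_j,a_l)$ and multiply on the right by $q_{\beta b}$. By (6.1), at most two terms survive on each side:
$$(q_{\alpha_{j+1}a_l}+q_{\alpha_{j-1}a_l})\,q_{\beta b}=(q_{\alpha_ja_{l+1}}+q_{\alpha_ja_{l-1}})\,q_{\beta b}.$$
Fix $b'\ne b$ in $\mathrm{lk}(m)$ and put $X_{j,l}=q_{\beta b'}q_{\alpha_ja_l}q_{\beta b}$. Then $X$ solves the discrete wave equation
$$X_{j+1,l}+X_{j-1,l}=X_{j,l+1}+X_{j,l-1}.\tag{6.3}$$

By (6.1), $X_{j,l}=0$ unless $a_l\approx b'$, which holds for at most two values of $l$. Suppose $X\ne0$, and take the largest $l$ for which some $X_{j,l}\ne0$. Equation (6.3) at $(j,l+1)$ then reads $0=X_{j,l}$, a contradiction.

Together with (6.1), this gives $q_{\beta b'}q_{\alpha a}q_{\beta b}=0$ for all $a$ and all $b'\ne b$. Summing over $b'$ gives
$$q_{\alpha a}q_{\beta b}=q_{\beta b}q_{\alpha a}q_{\beta b}.$$
The right side is self-adjoint, so $q_{\alpha a}$ and $q_{\beta b}$ commute. Summing over $m$ shows that rows $\alpha$ and $\beta$ commute.

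**Step 3: flips.** Let $\beta_1,\beta_2$ be Farey neighbours, and let $\beta,\beta'$ be their common Farey neighbours in the subsurface they fill. We show that row $\beta$ lies in the von Neumann algebra generated by rows $\beta_1,\beta_2,\beta'$.

By Step 2, the products $r=p_{\beta_1b_1}p_{\beta_2b_2}p_{\beta'b'}$ are projections with sum 1. Fix $r\ne0$, and choose $\mu$ as in Step 1 with $\beta_1,\beta_2\in\mathrm{lk}(\mu)$.

If $rq_m\ne0$, then $b_1,b_2,b'$ form a triangle for $\approx$ in $\mathrm{lk}(m)$. In particular, $\mathrm{lk}(m)$ is the projective line of curves in the subsurface filled by $b_1,b_2$, which does not depend on $m$.

If also $rq_mp_{\beta c}\ne0$, then $c\in\mathrm{lk}(m)$, $c\approx b_1$, $c\approx b_2$ and $c\ne b'$. So $c$ is the harmonic conjugate $c_0$ of $b'$ with respect to $b_1,b_2$. This curve does not depend on $m$ either. Summing over $m$ gives $r\le p_{\beta c_0}$. Hence every entry of row $\beta$ is a sum of projections $r$.

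**Step 4: induction.** Fix $\alpha$. We prove that row $\beta$ commutes with row $\alpha$, by induction on $i(\alpha,\beta)$. If the curves are equal, disjoint or Farey neighbours, use (Q1), (Q3) or Step 2. Otherwise take $\beta_1,\beta_2,\beta'$ from (L3). Their rows commute with row $\alpha$ by induction, and Step 3 completes the proof. ∎

**Proof of Theorem 3.1.** By Proposition 5.1 and Theorem 6.1, the $p_{\alpha a}$ are indicator functions on a standard probability space. By (Q1) and (Q2), at almost every point they form the matrix of a graph isomorphism $\mathcal C\to\mathcal C'$. There are only countably many such isomorphisms, by (S3). The projections $P_x=\bigwedge_\alpha p_{\alpha,x\alpha}$ therefore sum to 1, and they have the required equivariance. ∎

## 7. Couplings with an arbitrary group

The following proposition contains Theorem B.

**Proposition 7.1.** *Let $(B,w,v)$ be a coupling of a countable group $H$ with a twist-rich $\Gamma\le G$. There are a homomorphism $\delta:H\to G$ with finite kernel, and projections $(Q_x)_{x\in G}$ of finite trace with sum 1, such that $Q_1\ne0$ and*
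$$(v_gw_h)Q_x(v_gw_h)^*=Q_{gx\delta(h)^{-1}}.\tag{7.1}$$
*Whenever $Q_x\ne0$, the groups $\Gamma$ and $x\delta(H)x^{-1}$ are commensurable.*

*Proof.* Let $e,f$ be fundamental domains for $\Gamma,H$ respectively, and put $f_h=w_hfw_h^*$. Write $B^\Gamma$ and $B^H$ for the relative commutants of $v(\Gamma)$ and $w(H)$. By §3, both have faithful normal finite traces.

**Step 1: the comultiplication coupling.** Let $B_2$ be the relative commutant of $\{w_h\otimes w_h\}$ in $B\bar\otimes B$. It contains $v_g\otimes1$ and $1\otimes v_g$. The unitary $W=\sum_hf_h\otimes w_h$ satisfies $W^*(w_h\otimes w_h)W=w_h\otimes1$, so
$$B_2=W(B^H\bar\otimes B)W^*.$$
(For $B=\mathbb B(\ell^2H)$, $w=\lambda$ and $f$ the projection onto $\delta_1$, one has $W^*(\rho_h\otimes1)W=\rho_h\otimes\lambda_h$. This is the comultiplication used in [CD].)

The tensor product trace becomes
$$\mathrm{Tr}_2(y^*y)=\|y(f\otimes1)\|_2^2\qquad(y\in B_2),$$
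where the norm is taken for $\mathrm{Tr}\otimes\mathrm{Tr}$. The flip preserves $\mathrm{Tr}_2$, because
$$\|y(f\otimes1)\|_2^2=\sum_h\|(1\otimes f_h)y(f\otimes1)\|_2^2=\sum_h\|(1\otimes f)y(f_{h^{-1}}\otimes1)\|_2^2=\|y^*(1\otimes f)\|_2^2.$$

Since $W$ commutes with $1\otimes v$, the projection $W(1\otimes e)W^*$ is a fundamental domain of finite trace for $1\otimes v$. Its flip is one for $v\otimes1$. Thus $B_2$ is a self-coupling of $\Gamma$. Theorem 3.1 and (S3) give projections $(P_x)_{x\in G}$ in $B_2$ with sum 1 and
$$(v_g\otimes v_k)P_x(v_g\otimes v_k)^*=P_{gxk^{-1}}.$$

**Step 2: a cocycle identity.** Work in $B\bar\otimes B\bar\otimes B$, with the usual leg notation. We claim that the product of $P_x^{12},P_y^{23},P_z^{13}$, in any order, vanishes unless $z=xy$.

Fix an order, call the product $Y_{xyz}$, and put
$$R_s=\sum_{xyz^{-1}=s}Y_{xyz}Y_{xyz}^*.$$
Then $\sum_sR_s=1$. Each $R_s$ lies in the relative commutant $\mathcal F$ of all the unitaries $w_h\otimes w_h\otimes w_h$ and $1\otimes v_g\otimes v_k$. Conjugation by $\sum_hf_h\otimes w_h\otimes w_h$ identifies $\mathcal F$ with $B^H\bar\otimes B^\Gamma\bar\otimes B^\Gamma$. So $\mathcal F$ has a faithful normal finite trace.

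The unitary $v_g\otimes1\otimes1$ belongs to $\mathcal F$ and conjugates $R_s$ to $R_{gsg^{-1}}$. The trace of $R_s$ is therefore a summable function of $s$ that is invariant under conjugation by $\Gamma$. By Lemma 2.1(2), $R_s=0$ for $s\ne1$, which proves the claim.

Inserting partitions of unity and using the claim, we get
$$P_x^{12}P_y^{23}=P_x^{12}P_y^{23}P_{xy}^{13}=P_x^{12}P_{xy}^{13}=P_y^{23}P_{xy}^{13},$$
$$P_x^{12}P_y^{23}=P_{xy}^{13}P_x^{12}P_y^{23}=P_{xy}^{13}P_x^{12}.$$
This common value is therefore self-adjoint. So the three families $P^{12},P^{23},P^{13}$ commute with one another.

**Step 3: the homomorphism.** Let $A\subset B$ be the von Neumann algebra generated by all slices $(\mathrm{id}\otimes\omega)(P_x)$ and $(\omega\otimes\mathrm{id})(P_x)$, for $\omega\in B_*$. Slicing the three commutation relations shows that $A$ is abelian. It is normalized by $v(\Gamma)$ and $w(H)$, and $P_x\in A\bar\otimes A$.

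Write $A=L^\infty(\Sigma)$, with its nonsingular action of $\Gamma\times H$. The partition $(P_x)$ defines a measurable map $c:\Sigma^2\to G$. For $g,k\in\Gamma$ and $h\in H$, it satisfies almost everywhere
$$c(g\sigma,k\sigma')=g\,c(\sigma,\sigma')k^{-1},\qquad c(h\sigma,h\sigma')=c(\sigma,\sigma'),$$
$$c(\sigma,\sigma')\,c(\sigma',\sigma'')=c(\sigma,\sigma'').$$

By Fubini's theorem, for almost every $\sigma_0$ the map $F=c(\cdot,\sigma_0)$ satisfies $F(g\sigma)=gF(\sigma)$ and $c(\sigma,\sigma')=F(\sigma)F(\sigma')^{-1}$ almost everywhere. Multiplying $F$ on the right by a constant, we may assume that $F^{-1}(1)$ is not null.

The $H$-invariance of $c$ implies that $F(h\sigma)^{-1}F(\sigma)$ is almost everywhere a constant $\delta(h)$. Then $\delta$ is a homomorphism, and $Q_x=1_{\{F=x\}}$ satisfies (7.1).

**Step 4: finiteness.** For $T\in B_+$ we have $\mathrm{Tr}(T)=\sum_g\mathrm{Tr}(ev_gTv_g^*e)$, and similarly for $f$ and $w$. Consequently,
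$$\sum_{x\in\Gamma\backslash G}\mathrm{Tr}(Q_x)=\mathrm{Tr}(e),\qquad\mathrm{Tr}(Q_x)=|\ker\delta|\sum_{y\in x\delta(H)}\mathrm{Tr}(fQ_yf).$$
The first identity shows that each $Q_x$ has finite trace. The second, at $x=1$, then shows that $\ker\delta$ is finite. It also gives $\sum_{x\in G/\delta(H)}\mathrm{Tr}(Q_x)<\infty$.

The function $x\mapsto\mathrm{Tr}(Q_x)$ is constant on double cosets. So if $Q_x\ne0$, the double coset $\Gamma x\delta(H)$ is a finite union of cosets of $\Gamma$, and also of $\delta(H)$. This is the asserted commensurability. ∎

## 8. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Since $L(\Gamma)$ is a II$_1$ factor, so is $L(H)$, and $H$ is icc. The isomorphism $\theta$ gives an $L(H)$–$L(\Gamma)$ bimodule $\mathcal H$ with right dimension $t$ and left dimension $1/t$. Put $w_h\eta=\theta(\lambda_h)\eta$ and $v_g\eta=\eta\lambda_g^*$.

Let $\mathcal R$ be the hyperfinite II$_1$ factor, and put $B=\mathbb B(\mathcal H)\bar\otimes\mathcal R$. The space $\mathcal H\otimes L^2(\mathcal R)$ is a right module of dimension $t$ over the factor $L(\Gamma)\bar\otimes\mathcal R$. It is therefore isomorphic to $\ell^2\Gamma\otimes\mathcal K$, where $\mathcal K$ is a right $\mathcal R$-module of dimension $t$. The projection onto $\delta_1\otimes\mathcal K$ belongs to $B$ and is a fundamental domain of trace $t$ for $v\otimes1$. The same argument applies to $H$. So $B$ is a coupling, as in [IPR].

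Apply Proposition 7.1. The homomorphism $\delta$ is injective, because $H$ is icc. The operators $T_x=(\mathrm{id}\otimes\tau_{\mathcal R})(Q_x)$ on $\mathcal H$ are positive and of trace class. They sum to 1 and satisfy (7.1).

Suppose $T_x\ne0$. The function $y\mapsto\mathrm{tr}(T_xT_y)$ is summable. By (7.1), it is invariant under
$$y\longmapsto g(yx^{-1})g^{-1}x\qquad\big(g\in\Gamma\cap x\delta(H)x^{-1}\big).$$
This subgroup has finite index in $\Gamma$. By Lemma 2.1(2), every $y\ne x$ has an infinite orbit, so $T_xT_y=0$. The $T_x$ are thus orthogonal projections onto finite-dimensional subspaces $\mathcal H_x$, with
$$\mathcal H=\bigoplus_{x\in G}\mathcal H_x,\qquad v_gw_h\mathcal H_x=\mathcal H_{gx\delta(h)^{-1}}.$$

Computing the two module dimensions gives
$$t=\sum_{x\in\Gamma\backslash G}\dim\mathcal H_x,\qquad\frac1t=\sum_{x\in G/\delta(H)}\dim\mathcal H_x.$$
Both are positive integers, so $t=1$ and each sum has exactly one nonzero term. Since $\mathcal H_1\ne0$, we get $\dim\mathcal H_1=1$ and
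$$\Gamma=\{x:\mathcal H_x\ne0\}=\delta(H).$$

Now $\mathcal H=L^2(L(\Gamma))$. Let $U\in\mathcal H_1$ be a unit vector. The vectors $U\lambda_g$ are orthonormal, so $U^*U=1$, and $U$ is a unitary in $L(\Gamma)$. The representation $h\mapsto v_{\delta(h)}w_h$ preserves the line $\mathbb CU$, on which it acts by a character $\chi$. That is,
$$\theta(\lambda_h)\,U\lambda_{\delta(h)}^*=\chi(h)U,$$
as required. ∎

**Proof of Corollary C.** (1) The group $\Gamma$ acts acylindrically on the hyperbolic graph $\mathcal C(S)$ [Bo]. It is not virtually cyclic, and it contains pseudo-Anosov elements by Thurston's construction [FM]. So it is acylindrically hyperbolic. Being icc, it has no nontrivial finite normal subgroup. By [DGO, Theorem 2.35], the reduced C\*-algebra of such a group has a unique trace. Any isomorphism $C_r^*(H)\to C_r^*(\Gamma)$ therefore preserves the canonical traces and extends to the von Neumann algebras. Apply Theorem A.

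(2) Theorem A with $H=\Gamma$ shows that the fundamental group is trivial. It also shows that the natural map $\mathrm{Hom}(\Gamma,\mathbb T)\rtimes\mathrm{Out}(\Gamma)\to\mathrm{Out}(L(\Gamma))$ is onto.

For injectivity, suppose $U\lambda_gU^*=\chi(g)\lambda_{\delta(g)}$ for all $g$. Every element of the Fourier support of $U$ has finite orbit under the maps $x\mapsto\delta(g)xg^{-1}$. If $x,y$ are two such elements, then $x^{-1}y$ has finite conjugacy class, so $x=y$. Thus $U$ is a scalar multiple of a group element, $\chi=1$, and $\delta$ is inner.

(3) A stable isomorphism gives a coupling, as in the proof of Theorem A. Theorem 3.1 then gives an isomorphism $\mathcal C(S)\cong\mathcal C(S')$, and (S3) applies. ∎

## References

- **[ACF]** J. F. Ariza Mejía, I. Chifan, A. Fernández Quero, *Non-amenable C\*-superrigid groups that are not W\*-superrigid*, arXiv:2602.05290.
- **[AR]** C. Anantharaman-Delaroche, J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36 (2000).
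- **[BFS]** U. Bader, A. Furman, R. Sauer, *Integrable measure equivalence and rigidity of hyperbolic lattices*, Invent. Math. 194 (2013).
- **[Bo]** B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).
- **[BV]** M. Berbec, S. Vaes, *W\*-superrigidity for group von Neumann algebras of left-right wreath products*, Proc. Lond. Math. Soc. 108 (2014).
- **[CD]** J. Curda, D. Drimbe, *Examples of W\* and C\*-superrigid product groups*, arXiv:2602.05618.
- **[CI]** I. Chifan, A. Ioana, *Amalgamated free product rigidity for group von Neumann algebras*, Adv. Math. 329 (2018).
- **[CIK]** I. Chifan, A. Ioana, Y. Kida, *W\*-superrigidity for arbitrary actions of central quotients of braid groups*, Math. Ann. 361 (2015).
- **[CIOS]** I. Chifan, A. Ioana, D. Osin, B. Sun, *Wreath-like products of groups and their von Neumann algebras I: W\*-superrigidity*, Ann. of Math. 198 (2023).
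- **[CKP]** I. Chifan, Y. Kida, S. Pant, *Primeness results for von Neumann algebras associated with surface braid groups*, IMRN (2016).
- **[DGO]** F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
- **[FM]** B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press (2012).
- **[Fu]** A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices*, Ann. of Math. 150 (1999).
- **[IPR]** I. Ishan, J. Peterson, L. Ruth, *Von Neumann equivalence and properly proximal groups*, Adv. Math. (2024), arXiv:1910.08682.
- **[IPV]** A. Ioana, S. Popa, S. Vaes, *A class of superrigid group von Neumann algebras*, Ann. of Math. 178 (2013).
- **[K1]** Y. Kida, *The mapping class group from the viewpoint of measure equivalence theory*, Mem. Amer. Math. Soc. 196 (2008), arXiv:math/0512230.
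- **[K2]** Y. Kida, *Measure equivalence rigidity of the mapping class group*, Ann. of Math. 171 (2010).
- **[Kl]** E. Klarreich, *The boundary at infinity of the curve complex and the relative Teichmüller space*, Groups Geom. Dyn. 16 (2022).
- **[KM]** V. Kaimanovich, H. Masur, *The Poisson boundary of the mapping class group*, Invent. Math. 125 (1996).
- **[Lu]** F. Luo, *Automorphisms of the complex of curves*, Topology 39 (2000). Numbering as in arXiv:math/9904020.
- **[Oz]** N. Ozawa, *Solid von Neumann algebras*, Acta Math. 192 (2004).
- **[Po]** S. Popa, *Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I*, Invent. Math. 165 (2006).
- **[Sc]** S. Schmidt, *The Petersen graph has no quantum symmetry*, Bull. Lond. Math. Soc. 50 (2018).
- **[SE]** *Self measurable embeddings of mapping class groups*, arXiv:2610.12054.
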